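\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fz{\mathfrak{z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\db{\overline{\partial}}
\newcommand\SL{\mathrm{SL}}
\newcommand\SU{\mathrm{SU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
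\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tw}{Tw}

\begin{document}
\baselineskip=15pt

\title[The Margulis--Platonov conjecture over a real curve]{The
Margulis--Platonov conjecture over the function field of a real curve}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the normal subgroups of $G(K)$, where $K$ is the function field
of a real algebraic curve and $G$ is any simply connected, absolutely almost
simple $K$-group. Each noncentral one is given by congruence conditions at
finitely many places where $G$ is anisotropic, as Margulis and Platonov
conjectured for global fields. The proof uses equivariant gauge theory and
treats all types at once. As applications we obtain a criterion for
simplicity, and we list the normal subgroups of the rational loop group of a
compact, simply connected, simple Lie group.
\end{abstract}

\maketitle

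\section{Introduction}

It is an old problem to find the normal subgroups of the group of rational
points of a simple algebraic group. For isotropic groups, Tits \cite{Ti} showed
that, apart from a few cases over very small fields, the subgroup generated by
the unipotent radicals of the parabolic subgroups is simple modulo its center.
For anisotropic groups the answer depends on the arithmetic of the field. Over
a global field, Platonov and Margulis conjectured that for a simply connected
group all noncentral normal subgroups come from the non-archimedean places at
which the group remains anisotropic; see \cite[Chapter~9]{PR}. The work on
this case includes Kneser's theorem on orthogonal groups \cite{Kn}, the
finiteness theorem of Margulis \cite{Ma}, and the completion of inner type $A$
by Segev and Seitz \cite{Se}, \cite{SS}. Proofs for all types have recently
appeared in the preprints \cite{O1}, \cite{O2}.

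Function fields of real curves share much of the arithmetic of global fields.
Colliot-Th\'el\`ene \cite{CT} and Scheiderer \cite{Sch} established weak
approximation and the Hasse principle for linear groups over them, and Wu
\cite{Wu} has recently obtained approximation theorems for all rationally
connected varieties. These fields carry anisotropic groups of every type. To
our knowledge the normal subgroup problem over them has remained open, even
for the group of rational loops in a general compact simple Lie group. In that
case, generators are known for the classical groups and $G_2$ \cite{DFG}, and
de la Harpe \cite{Ha} found the maximal normal subgroups of the larger group of
smooth loops. The finiteness theorem of Margulis, which is the starting point
over global fields, has no counterpart here: the completions are not locally
compact, and noncentral normal subgroups can have uncountable index. We will
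see that the statement of the conjecture is nevertheless true.

Let $K$ be a finite extension of $\R(t)$. A \emph{place} of $K$ is a closed
point $v$ of the smooth projective curve with function field $K$, and $K_v$
denotes the completion. Let $G$ be a simply connected, absolutely almost simple
algebraic group over $K$, with Lie algebra $\fg$. Let $T$ be the set of places
$v$ such that $G$ is anisotropic over $K_v$. This set can be infinite.

\begin{definition}
A subgroup of $G(K)$ is \emph{$T$-open} if, for some finite subset
$V\subset T$, it contains the inverse image of a neighborhood of the identity
in $\prod_{v\in V}G(K_v)$.
\end{definition}

We first describe $G(K)$ as a group of equivariant meromorphic maps on a
Riemann surface. Using the space of invariant $\db$-operators, we then show
that every element of a suitable congruence subgroup can be deformed to the
identity inside that subgroup, with fixed poles. Finally we prove that the
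class of an element modulo a noncentral normal subgroup does not change during
such a deformation. The argument gives slightly more than the conjectured
statement.

\begin{theorem}\label{main}
Let $N$ be a noncentral subgroup of $G(K)$ which is normalized by a $T$-open
subgroup. Then $N$ is $T$-open. In particular, every noncentral normal or
subnormal subgroup of $G(K)$ is $T$-open.
\end{theorem}

Section~\ref{sec:ex} gives some consequences. It also shows that the theorem
fails if $\R$ is replaced by a non-archimedean real closed field.

\section{Simple groups over real curves}

\subsection{An equivariant description}

Let $H$ be the simply connected complex group of the same type as $G$, and
$\fh$ its Lie algebra. We fix an embedding of $H$ in a special linear group,
and use it to speak of meromorphic maps to $H$, of their poles, and of
congruences. The reduction to a finite group in the next proof is the one of
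Chernousov, Gille and Reichstein \cite{CGR}.

\begin{lemma}\label{model}
There are a compact connected Riemann surface $Y$ and a finite group $\Gamma$,
acting faithfully on $Y$ and by group automorphisms on $H$, with the following
properties. Each element of $\Gamma$ acts holomorphically on both, or
antiholomorphically on both. One has $K=\C(Y)^\Gamma$, and $G$ is the
$K$-group obtained from $H$ by Galois descent for this action. In particular,
$G(K)$ is the group of $\Gamma$-equivariant meromorphic maps from $Y$ to $H$.
\end{lemma}

\begin{proof}
Write $H=H_0(\C)$, with $H_0$ a Chevalley group over $\Z$. Let $S$ be a split
maximal torus of its adjoint group, and $\cN$ the normalizer of $S$ in
$\operatorname{Aut}(H_0)$. The group $\cN/S$ is finite and constant; let $n$ be
its order. Since $G$ has a maximal torus over $K$, it is the twist of $H_0$ by
a cocycle with values in $\cN$.

The group $\cN(\Z)$ maps onto $\cN/S$ with kernel $S[2]$. So $\cN/S[2]$ is the
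semidirect product of the torus $S/S[2]$ and $\cN/S$. Write the image of our
cocycle in it as $(s_\gamma,w_\gamma)$. Then $(s_\gamma)$ is a cocycle in the
torus twisted by $w$. This torus splits over an extension of degree dividing
$n$, so $(s_\gamma^n)$ is a coboundary. Hence the original cocycle is
cohomologous to a cocycle $(c_\gamma)$ with values in the finite group
$S[2n]\cdot\cN(\Z)\subset\operatorname{Aut}(H)$.

This cocycle is defined on the Galois group $\Gamma$ of a finite Galois
extension of $K$ containing $\C$. Write that extension as $\C(Y)$, and let
$\gamma\in\Gamma$ act on $H$ by $h\mapsto c_\gamma(\gamma(h))$, where
$\gamma(h)$ is given by the action of $\gamma$ on $\C$.
\end{proof}

If $\sigma\in\Gamma$ is an antiholomorphic involution, then $H^\sigma$ is a
real form of $H$. It is connected, because $H$ is simply connected.

\subsection{Local coordinates}\label{sec:local}

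At a point $y\in Y$ we always use a coordinate $z$, centered at $y$, in which
the stabilizer $\Gamma_y$ acts by rotations and reflections. Coordinates,
discs and other local data are chosen at one point of each orbit and
transported to the other points by $\Gamma$.

Let $K_y$ be the field of $\Gamma_y$-invariant germs of meromorphic functions
at $y$. Its completion is $K_v$, where $v$ is the place below $y$. The elements
of $G(K_y)$ and $\fg(K_y)$ are the $\Gamma_y$-equivariant meromorphic germs
with values in $H$ and $\fh$. The subgroups defined by $g\equiv1 \bmod z^M$
form a basis of neighborhoods of $1$ in $G(K_v)$. There are three kinds of
points.
\begin{itemize}
\item {\it Ramified points}: $\Gamma_y$ contains a nontrivial holomorphic
element. These are finite in number.

\item {\it Compact points}: $\Gamma_y=\{1,\sigma\}$, with
$\sigma(z)=\overline z$ and $H^\sigma$ compact. An element of $G(K_y)$ is then
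bounded on the real axis, so it has no pole.

\item {\it Admissible points}: $\Gamma_y$ is trivial, or
$\Gamma_y=\{1,\sigma\}$ with $\sigma(z)=\overline z$ and $H^\sigma$ noncompact.
Here $G$ is isotropic over $K_y$, and $\fh^{\Gamma_y}$ is spanned by its
nilpotent elements.
\end{itemize}

\subsection{Approximation and the local groups}

We will often use \emph{weak approximation}: for every finite set $V$ of
places, $G(K)$ is dense in $\prod_{v\in V}G(K_v)$. See \cite{CT}, \cite{Sch}.

We also need the following known case of the Kneser--Tits problem (compare
\cite{ChT}). By Puiseux's theorem it applies to the fields $K_v$ and $K_y$.

\begin{lemma}\label{KT}
Let $k$ be an extension of $K$ over which $G$ is isotropic, and suppose that
$k(\sqrt{-1})$ has cohomological dimension at most one. Then $G(k)$ is
generated by the elements $\exp X$ with $X\in\fg(k)$ nilpotent, and its proper
normal subgroups are central.
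\end{lemma}

\begin{proof}
The quotient of $G(k)$ by the subgroup generated by these elements is the group
$G(k)/R$ of $R$-equivalence classes \cite[Th\'eor\`eme~7.2]{Gi}. As $G(k)$ is
Zariski dense, it is generated by its regular semisimple elements. So for the
first assertion it suffices to see that $S(k)/R$ is trivial for each $k$-torus
$S$. By \cite{CS}, this group is $H^1(k,S')$ for a flasque torus $S'$. By
\cite{Sch}, $H^1(k,S')$ injects into the product of the groups $H^1(k',S')$,
where $k'$ runs over the real closures of $k$. These vanish, since a flasque
torus over a real closed field is quasi-trivial. The second assertion follows
from the first by \cite{Ti}.
\end{proof}

\section{Gauge theory}\label{sec:gauge}

Fix an integer $M\geq1$ and a finite $\Gamma$-stable set $F\subset Y$
containing the ramified points. Let $\Sigma\subset Y\setminus F$ be a nonempty
finite $\Gamma$-stable set of admissible points such that
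\begin{equation}\label{sigma}
\text{$\Sigma$ meets every component of $Y^\sigma\setminus F$ when $H^\sigma$
is noncompact,}
\end{equation}
where $\sigma$ runs over the antiholomorphic involutions in $\Gamma$. Put
$$
\Lambda=\{g\in G(K)\mid g \text{ is holomorphic off }\Sigma,
\text{ and } g\equiv1 \bmod z^M \text{ at each point of }F\}.
$$
We will show that $\Lambda$ is connected by paths of a special form.

\subsection{Elementary families}

A family $(f_p)_{p\in P}$ of meromorphic germs at $y$, indexed by a topological
space, is \emph{continuous} if, locally on $P$, there are an integer $k$ and a
disc on which $z^kf_p(z)$ is holomorphic in $z$ and continuous in $(p,z)$.

\begin{definition}\label{elem}
Let $y$ be admissible. A family $(u_p)_{p\in P}$ in $G(K_y)$ is
\emph{elementary} if, near each $p_0\in P$, it can be written as
\begin{equation}\label{eq:elem}
u_p=\exp(f_{1,p}X_1)\cdots\exp(f_{l,p}X_l)\,u_{p_0},
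\end{equation}
where the $X_j\in\fg(K_y)$ are nilpotent and the $(f_{j,p})$ are continuous
families in $K_y$ with $f_{j,p_0}=0$. A family of equivariant maps
$u_p:Y\setminus\Sigma\to H$, meromorphic near $\Sigma$, is \emph{elementary} if
it is continuous on $P\times(Y\setminus\Sigma)$ and its germs at each point of
$\Sigma$ form an elementary family.
\end{definition}

Products and inverses of elementary families are elementary, because conjugates
of nilpotent elements are nilpotent. Constant families are elementary, and so
is $\exp(f_pX)$ for $X$ nilpotent and $(f_p)$ continuous. A continuous family
of \emph{holomorphic} germs $u_p\in G(K_y)$ is elementary too. To see this,
take a complex basis $(X_j)$ of $\fh$ consisting of nilpotent elements of
$\fh^{\Gamma_y}$, and express $u_pu_{p_0}^{-1}$ in the $\Gamma_y$-equivariant
chart $(x_j)\mapsto\prod_j\exp(x_jX_j)$ of $H$.

Let $\Lambda^0$ be the set of elements which are joined to $1$ by an elementary
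path in $\Lambda$. It is a normal subgroup of $\Lambda$. If $(g_p)$ is an
elementary family in $\Lambda$ and $P$ is locally path connected, then the
class of $g_p$ in $\Lambda/\Lambda^0$ is locally constant.

\begin{theorem}\label{connected}
One has $\Lambda^0=\Lambda$.
\end{theorem}

For the rest of this section fix $g\in\Lambda$. At each $y\in\Sigma$, use
Lemma~\ref{KT} to write
\begin{equation}\label{fact}
g=\exp(X_1)\cdots\exp(X_l),\qquad X_j\in\fg(K_y)\ \text{nilpotent}.
\end{equation}
Rescale the coordinates so that the discs $|z|\leq2$ around the points of
$F\cup\Sigma$ are disjoint, and the $X_j$ are holomorphic on $0<|z|\leq 2$. Let
$\Delta$ be the union of the discs $|z|<1$.

\subsection{Invariant operators}

We use the action of the gauge group on $\db$-operators \cite{AB}, with the
real structure imposed on both, as in \cite{BHH} for vector bundles and
\cite{BGH} for principal bundles. Our gauge transformations may have poles.

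Let $\cA$ be the real Banach space of $\Gamma$-invariant $\fh$-valued
$(0,1)$-forms on $Y$, of H\"older class $C^{0,1/2}$, which vanish on $\Delta$.
Let $\cG$ be the group of equivariant maps $u:Y\setminus\Sigma\to H$, locally
of class $C^{1,1/2}$, which are meromorphic on $\Delta$ and satisfy
$u\equiv1\bmod z^M$ at $F$. It acts on $\cA$ on the right by
$$
\alpha\cdot u=\Ad(u^{-1})\alpha+u^{-1}\db u.
$$
The stabilizer of $0$ is $\Lambda$. The next lemma is an analytic form of the
deformation argument used in uniformization theorems for bundles; compare
\cite{DS}.

\begin{lemma}\label{lift}
Let $\alpha_0\in\cA$. There is an elementary family $(w_\alpha)$ in $\cG$,
indexed by a neighborhood of $\alpha_0$ in $\cA$, such that
$\alpha_0\cdot w_\alpha=\alpha$.
\end{lemma}

\begin{proof}
Give $E=\fh\otimes\cO_Y(-MF)$ the holomorphic structure
$\db_0=\db+\ad\alpha_0$. Let $\Omega^0$ be the space of invariant $C^{1,1/2}$
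sections of $E$, and $\Omega^1$ the space of invariant $E$-valued $(0,1)$-forms
of class $C^{0,1/2}$. Then $\cA\subset\Omega^1$, and
$\db_0:\Omega^0\to\Omega^1$ has finite dimensional kernel.

Fix $y\in\Sigma$. For large $k$ we have $H^1(Y,E(k\,\Gamma y))=0$. After
averaging over $\Gamma$, it follows that each element of $\Omega^1$ is
$\db_0\xi$ for an invariant section $\xi$ with poles of order at most $k$ on
the orbit $\Gamma y$. Near $y$, the section $\xi$ is the sum of a $C^{1,1/2}$
section and a polar part lying in $\bigoplus_{i=1}^k z^{-i}\fh^{\Gamma_y}$.
This space has a real basis of elements $z^{-i}X$ with $X$ nilpotent. Multiply
them by a cutoff function of $|z|$, equal to $1$ for $|z|\leq3/2$ and supported
in $|z|<2$, and extend them equivariantly. Call the resulting sections
$\xi_1,\dots,\xi_l$. For $(t,\eta)\in\R^l\times\Omega^0$ put
$$
w(t,\eta)=\exp(t_1\xi_1)\cdots\exp(t_l\xi_l)\exp\eta .
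$$
The first $l$ factors are holomorphic on $\Delta\setminus\Sigma$, where
$\alpha_0=0$. So $(t,\eta)\mapsto\alpha_0\cdot w(t,\eta)$ is a smooth map to
$\Omega^1$. Its derivative at the origin is
$(t,\eta)\mapsto\db_0(\sum t_j\xi_j+\eta)$, which is surjective with finite
dimensional kernel. Hence the map has a continuous right inverse near
$\alpha_0$, sending $\alpha_0$ to the origin. Let $w_\alpha$ be the
corresponding value of $w$.

If $\alpha\in\cA$, then $\alpha$ and $\alpha_0$ both vanish on $\Delta$, so the
factor $\exp\eta$ is holomorphic there. Thus $w_\alpha\in\cG$, and the family
is elementary by the remarks after Definition~\ref{elem}.
\end{proof}

\subsection{Homotopy classes of gauge transformations}

We now join $g$ to $1$ in $\cG$. The obstructions lie in the fundamental groups
of the real forms, and the poles at the real points of $\Sigma$ will remove
them. We recall a standard fact.

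\begin{lemma}\label{pi1}
For a real form $H^\sigma$ of $H$, the group $\pi_1(H^\sigma)$ is generated by
the images of $\pi_1(\SL_2(\R))$ under real algebraic homomorphisms
$\SL_2(\R)\to H^\sigma$.
\end{lemma}

\begin{proof}
Let $\theta$ be the holomorphic extension of a Cartan involution. As in the
construction of Vogan diagrams \cite[\S VI.8]{Kna}, choose a $\theta$-stable
maximally compact Cartan subgroup, with complexification $S$, and a
$\theta$-stable system of simple roots. Then $\sigma$ acts on the roots as
$-\theta$. The lattice $X_*(S)^\theta$ is the fundamental group of a maximal
torus of a maximal compact subgroup, so it maps onto $\pi_1(H^\sigma)$. Since
$H$ is simply connected, the sums over the $\theta$-orbits of simple coroots
form a basis of this lattice. Each orbit determines a $\sigma$-stable simply
connected subgroup of type $A_1$, $A_1\times A_1$ or $A_2$, whose real form is
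$\SU(2)$, $\SL_2(\R)$, $\SL_2(\C)$ or $\SL_3(\R)$. The corresponding basis
element is a loop in this real form. Now $\SU(2)$ and $\SL_2(\C)$ are simply
connected, and $\pi_1(\SL_2(\R))$ maps onto $\pi_1(\SL_3(\R))$.
\end{proof}

\begin{lemma}\label{path}
There is an elementary path $(\varphi_s)_{0\leq s\leq1}$ in $\cG$ from $1$ to
$g$ which is smooth on $[0,1]\times(Y\setminus\Sigma)$.
\end{lemma}

\begin{proof}
We begin on the discs $|z|\leq2$. Around a point of $F$ put
$\varphi_s(z)=g(sz)$. Around a point of $\Sigma$ put
$\varphi_s=\prod_j\exp(sX_j)$, with the $X_j$ of \eqref{fact}.

At a point $y\in\Sigma$ with $\Gamma_y=\{1,\sigma\}$, we are free to multiply
this path by an elementary loop based at $1$. Let $x_\pm(f)$ be the upper and
lower unipotent matrices in $\SL_2$ with off-diagonal entry $f$, and put
$$
\omega_s(f)=\bigl(x_+(sf)\,x_-(-s/f)\,x_+(sf)\bigr)^2 .
$$
For real $f\neq0$ this is a path from $1$ to $-1$ in $\SL_2(\R)$. It is
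homotopic to a half turn, whose direction is given by the sign of $f$. So the
elementary loop $\omega_s(z)\omega_s(1)$ generates $\pi_1(\SL_2(\R))$ at $z=2$
and is null-homotopic at $z=-2$. Replacing $z$ by $-z$ exchanges these points.
By Lemma~\ref{pi1}, we can therefore change the homotopy classes of the two
paths $\varphi_s(2)$ and $\varphi_s(-2)$ independently, by arbitrary elements
of $\pi_1(H^\sigma)$.

Let $Y_0$ be the complement of the open discs $|z|<2$. We must extend
$\varphi$ equivariantly to $[0,1]\times Y_0$, given its values on
$\{0,1\}\times Y_0$ and $[0,1]\times\partial Y_0$. Use an invariant
triangulation of $Y_0$ in which the stabilizer of each cell fixes that cell
pointwise. There are no ramified points in $Y_0$. So the points with
nontrivial stabilizer form disjoint circles and arcs $\ell$, each fixed by one
involution $\sigma$, and $[0,1]\times\ell$ has to be mapped into $H^\sigma$.

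If $H^\sigma$ is compact, it is connected and simply connected, and we extend
over $[0,1]\times\ell$ one orbit of cells at a time. If $H^\sigma$ is
noncompact, then by \eqref{sigma} $\ell$ is an arc with an end on the boundary
of a disc around a point of $\Sigma$. A nontrivial finite group cannot act
freely on a closed interval, so the stabilizer of $\ell$ is $\{1,\sigma\}$. In
particular the two ends of $\ell$ lie in different orbits. The obstruction to
extending over the rectangle $[0,1]\times\ell$ lies in $\pi_1(H^\sigma)$. We
remove it by changing the path at the end just mentioned, which does not affect
the obstructions of arcs in other orbits.

The group $\Gamma$ permutes the remaining cells of $[0,1]\times Y_0$ freely.
They have dimension at most three and $H$ is $2$-connected, so $\varphi$
extends over them. Finally, reparametrize the path to be constant near $s=0$
and $s=1$, and smooth it equivariantly, leaving it unchanged on $\Delta$ and
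for $s=0,1$; see \cite[\S VI.4]{Br}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connected}]
By Lemma~\ref{lift} the orbits of $\cG$ in $\cA$ are open. As $\cA$ is
connected, there is only one orbit. Hence
$$
q:\Lambda^0\backslash\cG\longrightarrow\cA,\qquad \Lambda^0u\longmapsto0\cdot u
$$
is surjective, and $\Lambda/\Lambda^0$ acts simply transitively on its fibers.

Let $(u_p)$ and $(u'_p)$ be elementary families in $\cG$, indexed by a locally
path connected space, with $0\cdot u_p=0\cdot u'_p$. Then $u'_pu_p^{-1}$ is an
elementary family in $\Lambda$, so its class in $\Lambda/\Lambda^0$ is locally
constant. We use this twice. First, for each $u\in\cG$, Lemma~\ref{lift} with
$\alpha_0=0\cdot u$ gives a local section $\alpha\mapsto\Lambda^0uw_\alpha$ of
$q$. These sections have locally constant transition functions, so they make
$q$ a covering map. Second, comparison with these sections shows that the path
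$s\mapsto\Lambda^0\varphi_s$ is continuous in the covering space.

The covering is trivial because $\cA$ is a vector space. Both ends of the path
lie over $0$, so they coincide. This means that $g\in\Lambda^0$.
\end{proof}

\section{Products of conjugacy classes}

This section concerns only the complex group $H$. For $a,h\in H^m$ put
$$
\Phi_a(h)=(h_1a_1h_1^{-1})\cdots(h_ma_mh_m^{-1}).
$$
Write $p_i=a_1\cdots a_i$, with $p_0=1$. The derivative of $\Phi_a$ at $h=1$,
translated on the right to the identity, is
$$
L_a:\fh^m\longrightarrow\fh,\qquad
L_a\xi=\sum_{i=1}^m(\Ad p_{i-1}-\Ad p_i)\,\xi_i .
$$
We need rational maps which preserve the fibers of $\Phi_a$ and move the point
$1$ in every direction of $\ker L_a$. We obtain them from algebraic versions of
Goldman's twist flows \cite{Go}.

\subsection{Twists}

For $x\in H$ write $\fz(x)=\ker(1-\Ad x)$.

\begin{lemma}\label{cent}
There are a dense Zariski open set $H'\subset H$ of regular semisimple
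elements and a rational map $u:H\times\C^r\dashrightarrow H$, regular along
$H'\times\{0\}$, such that $u(x,0)=1$, the element $u(x,t)$ commutes with $x$,
and $\partial_tu(x,0)$ has image $\fz(x)$ for all $x\in H'$.
\end{lemma}

\begin{proof}
The centralizer $S$ of the generic point of $H$ is a torus over $\C(H)$. Let
$E$ be a finite extension which splits it. The Weil restriction of $S_E$ is an
open subset of an affine space over $\C(H)$, and we take its identity as
origin. The norm from this Weil restriction to $S$ is a smooth homomorphism.
Spread it out over an open subset of $H$.
\end{proof}

For $J\subset\{1,\dots,m\}$ and $b\in H^m$, let $b_J$ be the product of the
$b_j$ with $j\in J$. For $l\notin J$, let $c_l$ be the product of the $b_j$
with $j\in J$ and $j>l$. All products are taken in increasing order. Then
\begin{equation}\label{braid}
b_1\cdots b_m=b_J\prod_{l\notin J}c_l^{-1}b_lc_l .
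\end{equation}
Take $b_i=h_ia_ih_i^{-1}$ and $u=u(b_J,t)$. The \emph{twist along $J$} is the
substitution
$$
h_j\longmapsto uh_j\quad(j\in J),\qquad
h_l\longmapsto uc_lu^{-1}c_l^{-1}h_l\quad(l\notin J).
$$
It is rational in $(a,h,t)$. It fixes $b_J$ and each $c_l^{-1}b_lc_l$, so by
\eqref{braid} it preserves $\Phi_a(h)$. If $a_J\in H'$, it is regular at
$(a,1,0)$. The image of its $t$-derivative there consists of the vectors
\begin{equation}\label{tw}
\xi_j=X\quad(j\in J),\qquad \xi_l=X-\Ad(c_l)X\quad(l\notin J),
\end{equation}
where $X\in\fz(a_J)$ and the $c_l$ are now formed from $a$.

\subsection{The twists span the kernel}

Put $e=(\dim\fh)^2$ and suppose that $m\geq3e$. Divide $\{1,\dots,3e\}$ into
three consecutive blocks $I_1,I_2,I_3$ of length $e$. Let $\mathcal J$ consist
of the pairs $\{i,j\}$ with $i\in I_1$ and $j>e$, the pairs with $i\in I_2$ and
$j\in I_3$, and the triples with one element in each block. Call $a\in H^m$
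\emph{general} if $(\Ad a_i)_{i\in I_k}$ is a basis of $\End\fh$ for $k=1,2,3$,
and $a_J\in H'$ for all $J\in\mathcal J$. This is a Zariski open condition.

\begin{proposition}\label{spray}
There is a rational map $\Tw:H^m\times H^m\times\C^q\dashrightarrow H^m$ with
$$
\Tw(a,h,0)=h,\qquad \Phi_a(\Tw(a,h,\tau))=\Phi_a(h),
$$
which for every general $a$ is regular at $(a,1,0)$, and such that
$\partial_\tau\Tw(a,1,0)$ has image $\ker L_a$.
\end{proposition}

\begin{proof}
Let $\Tw$ be the composition of the twists along all $J\in\mathcal J$, with
independent parameters. Let $a$ be general. We must show that the vectors
\eqref{tw} span $\ker L_a$. Let $\eta\in\fh^m$ be orthogonal to all of them for
the Killing form $\langle\,,\rangle$. It suffices to show that $\eta$ is
orthogonal to $\ker L_a$. Put
$$
s_j=\eta_1+\dots+\eta_j,\qquad s_0=0,\qquad
\theta_j=s_j-\Ad(a_j^{-1})s_{j-1}.
$$

Let $J=\{j_1<\dots<j_k\}\in\mathcal J$. Put $C_i=a_{j_i}\cdots a_{j_k}$,
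$C_{k+1}=1$ and $j_0=0$. The pairing of $\eta$ with \eqref{tw} is
$\langle X,\Theta_J\rangle$, where
\begin{align*}
\Theta_J&=\sum_{i=1}^m\eta_i-\sum_{l\notin J}\Ad(c_l^{-1})\eta_l\\
&=s_{j_k}-\sum_{i=1}^k\Ad(C_i^{-1})(s_{j_i-1}-s_{j_{i-1}})
=\sum_{i=1}^k\Ad(C_{i+1}^{-1})\,\theta_{j_i}.
\end{align*}
Deform each $a_j$ to $a_j\exp(\epsilon\theta_j)$. The last expression shows
that $a_J$ is deformed to $a_J\exp(\epsilon\Theta_J)$, to first order. Since
$\Theta_J$ is orthogonal to $\fz(a_J)$, it lies in the image of
$1-\Ad a_J^{-1}$. So this deformation is tangent to the conjugacy class of
$a_J$, and $\tr\Ad a_J$ is stationary for every $J\in\mathcal J$.

Write $A_j=\Ad a_j$ and $\dot A_j=A_j\ad\theta_j$. Define linear endomorphisms
$\delta_1,\delta_2,\delta_3$ of $\End\fh$ by $\delta_kA_j=\dot A_j$ for
$j\in I_k$. The pairs in $\mathcal J$ give
$$
\tr(\delta_k(x)\,y)+\tr(x\,\delta_l(y))=0\qquad(k<l,\ \ x,y\in\End\fh).
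$$
Hence the three $\delta_k$ are equal to a single map $\delta$, which is skew
for the trace form. The pairs $\{i,j\}$ with $i\in I_1$ then show that
$\dot A_j=\delta A_j$ for $j>3e$ as well. The triples give
$$
\tr\bigl((\delta(x)y+x\delta(y))\,w\bigr)=-\tr(xy\,\delta(w))
=\tr(\delta(xy)\,w).
$$
So $\delta$ is a derivation of $\End\fh$, and $\delta x=xQ-Qx$ for some
$Q\in\End\fh$. Thus $\ad\theta_j=Q-A_j^{-1}QA_j$ for all $j$. Apply an
$H$-equivariant projection of $\End\fh$ onto $\ad\fh$, and let $\ad\zeta$ be the
image of $Q$. We get $\theta_j=\zeta-\Ad(a_j^{-1})\zeta$, that is,
$$
s_j-\zeta=\Ad(a_j^{-1})(s_{j-1}-\zeta).
$$
Therefore $s_j=\zeta-\Ad(p_j^{-1})\zeta$ and
$\eta_j=(\Ad p_{j-1}^{-1}-\Ad p_j^{-1})\zeta$. It follows that
$\sum_j\langle\eta_j,\xi_j\rangle=\langle\zeta,L_a\xi\rangle$ for all $\xi$,
and this vanishes on $\ker L_a$.
\end{proof}

\section{Normal subgroups}

Let $N\subset G(K)$ be a noncentral subgroup, normalized by a $T$-open subgroup
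$U$. If $v\notin T$, then $U$ is dense in $G(K_v)$ by weak approximation, so
the closure of $N$ in $G(K_v)$ is normal. By Lemma~\ref{KT},
\begin{equation}\label{dense}
N\text{ is dense in }G(K_v)\text{ for every }v\notin T.
\end{equation}
In particular, $N$ is Zariski dense in $G$.

By a \emph{relation} we mean a finite sequence $a$ of elements of $N$ whose
product is $1$. We apply $\Phi_a$ and $L_a$ pointwise on $Y$. Note that
$\Phi_a(h)\in N$ if the components of $h$ lie in $U$.

\subsection{Choosing the level}

By Zariski density, no nonzero vector of $\fg$ is fixed by $N$. So there are
$n_1,\dots,n_k\in N$ with $\sum_j(1-\Ad n_j)\fg=\fg$. For the relation
$$
b=(n_1,n_1^{-1},\dots,n_k,n_k^{-1}),
$$
the map $L_b$ is therefore surjective at all but finitely many points of $Y$.
Choose a finite $\Gamma$-stable set $F\subset Y$ such that:
\begin{itemize}
\item $F$ contains the ramified points;
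\item outside $F$, the $n_j$ are holomorphic and $L_b$ is surjective;
\item for large $\nu$, the group $U$ contains every $g\in G(K)$ with
$g\equiv1\bmod z^\nu$ at $F$.
\end{itemize}
Choose $c\geq1$ such that, at each $y\in F$, the orders of the poles of the
components of $b$ have sum at most $c$, and $L_b(\fh^{2k}\otimes\cO_{Y,y})$
contains $z^c\fh\otimes\cO_{Y,y}$. Fix $\nu\geq3c$ as in the third condition,
and put $M=\nu+c$.

Let $\eta$ be a holomorphic $\fh^{2k}$-valued germ at $y\in F$ which is
divisible by $z^\nu$. Expanding the product gives $L_b\eta=O(z^{\nu-c})$ and
$\Phi_b(\exp\eta)=1+L_b\eta+O(z^{2\nu-c})$. So $\Phi_b(\exp\eta)$ is
holomorphic and equal to $1$ at $y$. Since $2\nu-2c\geq M$, we have
\begin{equation}\label{lin}
\log\Phi_b(\exp\eta)\equiv L_b\eta \mod z^M .
\end{equation}

\subsection{Deforming relations}

Let $\Sigma$ and $\Lambda$ be as in Section~\ref{sec:gauge}, for the $F$ and
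$M$ just chosen.

\begin{proposition}\label{open}
Let $(g_s)$ be an elementary path in $\Lambda$ with $g_{s_0}=1$. Then
$g_s\in N$ for all $s$ near $s_0$.
\end{proposition}

We will solve $\Phi_a(h)=g_s$, for a suitable relation $a$, on some discs and
on their complement, and then glue, as in patching arguments \cite{HHK}. The
obstruction to gluing is removed by twists whose parameters have poles. They
play the part of the rational curves attached to a section in \cite{GHS} and
\cite{Wu}.

\begin{proof}
Throughout, $s$ is close to $s_0$.

{\it Step 1: local solutions.} Let $y$ run over representatives of
$\Sigma/\Gamma$. At $y$ write $g_s=\prod_j\exp(f_{j,s}X_j)$, as in
\eqref{eq:elem}. By the Jacobson--Morozov theorem there is $d_j\in G(K_y)$ with
$\Ad(d_j)X_j=4X_j$. Put $x_{j,s}=\exp(-f_{j,s}X_j/3)$. Then
$$
x_{j,s}\,d_j\,x_{j,s}^{-1}\,d_j^{-1}=\exp(f_{j,s}X_j).
$$
The orders of the poles of $g_s^{\pm1}$ and $x_{j,s}^{\pm1}$ at $y$ are bounded
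independently of $s$. So by \eqref{dense} we can choose $n_{y,j}\in N$, close to
$d_j$, such that
\begin{equation}\label{locsol}
g_s^{-1}\prod_j x_{j,s}\,n_{y,j}\,x_{j,s}^{-1}\,n_{y,j}^{-1}
\quad\text{is holomorphic at $y$ for all $s$.}
\end{equation}
Let $a'$ be the relation obtained by listing the pairs
$(n_{y,j},n_{y,j}^{-1})$, for one $y$ after another and in increasing order of
$j$.

{\it Step 2: a general relation.} For $r_1,\dots,r_{3e}\in N$ form the
relations
$$
a''=\bigl(r_1,\dots,r_{3e},(r_1\cdots r_{3e})^{-1},a'\bigr),\qquad a=(a'',b),
$$
and let $m$ be the length of $a$. Each condition in the definition of a general
sequence is a nonempty Zariski open condition on $(r_i)$, over $\C(Y)$. Indeed,
$\Ad H$ spans $\End\fh$ by Burnside's theorem, and each word $a_J$ with
$J\in\mathcal J$ contains some letter $r_i$ exactly once. As $N$ is Zariski
dense, we can choose the $r_i$ so that $a(y)$ is general for all but finitely
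many $y\in Y$.

Let $B$ be the union of $F$, $\Sigma$ and the set of poles of $a$. Choose a
point $y_1\notin B$, with trivial stabilizer, such that $a(y_1)$ is general.
Rescale the coordinates at the points of $B\cup\Gamma y_1$ so that the discs
$|z|\leq2$ are disjoint, the data of Step~1 are holomorphic on $0<|z|\leq2$,
and $a(z)$ is general on the whole disc around $y_1$. Let $D$ be the union of
the discs $|z|<2$, let $W$ be the complement of the discs $|z|\leq1$, and put
$A=D\cap W$.

Define an equivariant meromorphic map $k_s:D\to H^m$ as follows. On the disc
around a representative $y\in\Sigma$, its component at the position of
$n_{y,j}$ is $x_{j,s}$, for each $j$, and its other components are $1$. On the
discs not centered in $\Sigma$ it is $1$. Note that $k_{s_0}=1$.

{\it Step 3: the linearized equation.} Consider the equivariant bundle
$$
\cE=\bigl(\fh^{m-2k}\otimes\cO_Y(-\mu B)\bigr)\oplus
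\bigl(\fh^{2k}\otimes\cO_Y(-\nu F)\bigr),
$$
whose summands correspond to $a''$ and $b$. Write its sections as
$\xi=(\xi'',\eta)$, and write $k_s=(k_s'',1)$. Take $\mu\geq\nu$ so large that
the following hold for every holomorphic section $\xi''$ of the first summand
near a point of $B$:
\begin{itemize}
\item $L_{a''}\xi''$ is holomorphic, and is divisible by $z^M$ at $F$;
\item $g_s^{-1}\Phi_{a''}(k''_s\exp\xi'')$ is holomorphic, and is congruent to
$1$ modulo $z^M$ at $F$.
\end{itemize}
This is possible because both statements hold for $\xi''=0$, by \eqref{locsol}
and the definition of $\Lambda$, and all the poles involved have bounded order.

We have $L_a\xi=L_{a''}\xi''+L_b\eta$. Thus $L_a$ is a homomorphism of sheaves
from $\cE$ to $\fh\otimes\cO_Y$. Let $\cL$ be its image and $\cK$ its kernel, so
that
\begin{equation}\label{seq}
0\longrightarrow\cK\longrightarrow\cE\longrightarrow\cL\longrightarrow0
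\end{equation}
is an exact sequence of equivariant vector bundles on $Y$. By the choice of $F$
and $M$, the sheaf $\cL$ equals $\fh\otimes\cO_Y$ outside $F$ and contains
$\fh\otimes\cO_Y(-MF)$. The sequence \eqref{seq} splits holomorphically on any
proper open subset of $Y$, since such a subset is Stein. On an invariant subset
we can average to make the splitting equivariant. In particular there is an
equivariant holomorphic projection $\pi:\cE\to\cK$ near $\overline A$.

We write $\cE(D)$, $\cL(W)$, $\cK(A)$, and so on, for the real Banach spaces of
\emph{bounded invariant} holomorphic sections. The splittings show that
$\cE(D)\to\cL(D)$ and $\cE(W)\to\cL(W)$ are surjective.

Choose $d$ with $H^1(Y,\cK(d\,\Gamma y_1))=0$. Let
$\cP=\bigoplus_{i=1}^d z^{-i}\C^q$, where $z$ is the coordinate at $y_1$. By
Proposition~\ref{spray}, $S(z)=\partial_\tau\Tw(a(z),1,0)$ maps $\C^q$ onto the
fiber of $\cK$ at $z$. For $\tau\in\cP$, extend $S\tau$ equivariantly to the
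discs around $\Gamma y_1$, and by zero to the other discs. We claim that
\begin{equation}\label{cousin}
\cK(D)\oplus\cK(W)\oplus\cP\longrightarrow\cK(A),\qquad
(\xi_D,\xi_W,\tau)\longmapsto\xi_D+S\tau-\xi_W
\end{equation}
is surjective. By the vanishing of $H^1$ and averaging, each $f\in\cK(A)$ is
$f_D-f_W$, where $f_D$ and $f_W$ are invariant sections over $D$ and $W$,
holomorphic except for poles of $f_D$ of order at most $d$ on $\Gamma y_1$.
Choose $\tau$ so that $S\tau$ has the same polar parts as $f_D$. Then
$f_D-S\tau$ is bounded on the discs $|z|\leq3/2$, and $f_W$ is bounded outside
them. Since $f$ and $S\tau$ are bounded on $A$, both sections are bounded
everywhere. This proves the claim.

{\it Step 4: gluing.} For small $(\xi_D,\xi_W,\tau)$ in
$\cE(D)\oplus\cE(W)\oplus\cP$, put $h_W=\exp\xi_W$. Define $h_D$ on $D$ by
$$
h_D=k_s\exp\xi_D\ \text{ around }B,\qquad
h_D=\Tw(a,\exp\xi_D,\tau)\ \text{ around }y_1,
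$$
and by equivariance around the other points of $\Gamma y_1$. On the annulus
around $y_1$ the argument of $\Tw$ is uniformly close to $(a(z),1,0)$, where
$\Tw$ is regular. As $\Tw$ is rational and its argument is meromorphic, $h_D$
is meromorphic on the whole disc. So $h_D$ is an equivariant meromorphic map on
$D$ which is holomorphic and close to $1$ on $A$. On every disc we have
$$
g_s^{-1}\Phi_a(h_D)=g_s^{-1}\Phi_{a''}(k_s''\exp\xi_D'')\cdot\Phi_b(\exp\eta_D).
$$
By Step~3 and \eqref{lin} this is holomorphic on $D$. It is close to $1$ on
$A$, hence on $D$ by the maximum principle. At $F$ its logarithm is congruent to
$L_a\xi_D$ modulo $z^M$, again by Step~3 and \eqref{lin}. So the logarithm lies
in $\cL(D)$, and we obtain a map
$$
\Xi_s(\xi_D,\xi_W,\tau)=\Bigl(\log\bigl(g_s^{-1}\Phi_a(h_D)\bigr),\
\log\bigl(g_s^{-1}\Phi_a(h_W)\bigr),\ \pi(\log h_D-\xi_W)\Bigr)
$$
with values in $\cL(D)\oplus\cL(W)\oplus\cK(A)$. It is defined on a ball which
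does not depend on $s$.

Restriction embeds $\cL(D)$ as a closed subspace of $\cL(A)$. On $\overline A$
and $\overline W$ the data used there have no poles, and they depend
continuously on $s$ in the supremum norm. Therefore $\Xi_s$ is differentiable,
and both it and its derivative are jointly continuous in $s$ and the other
variables. We have $\Xi_{s_0}(0)=0$, and the derivative of $\Xi_{s_0}$ at $0$ is
$$
(\xi_D,\xi_W,\tau)\longmapsto
\bigl(L_a\xi_D,\ L_a\xi_W,\ \pi(\xi_D+S\tau-\xi_W)\bigr).
$$
This is surjective: we can prescribe the first two components, and then correct
the third by \eqref{cousin}. By the implicit function theorem for maps with
surjective derivative, $\Xi_s$ has a zero for each $s$ near $s_0$, and this
zero tends to $0$ as $s\to s_0$.

At such a zero, $\Phi_a(h_D)=g_s=\Phi_a(h_W)$ and $\pi\log h_D=\pi\log h_W$ on
$A$. For $y\in\overline A$, the map
$\xi\mapsto(\Phi_{a(y)}(\exp\xi),\pi_y\xi)$ has invertible derivative at
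$0\in\fh^m$. By compactness it is injective on a ball whose radius is
independent of $y$. Hence $h_D=h_W$ on $A$.

The two maps thus define an equivariant meromorphic map on $Y$, that is, an
element $h\in G(K)^m$. Its components are congruent to $1$ modulo $z^\nu$ at
$F$, so they lie in $U$. Consequently $g_s=\Phi_a(h)\in N$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $g\in G(K)$ satisfy $g\equiv1\bmod z^M$ at $F$. Its poles are unramified,
so they are admissible by \S\ref{sec:local}. Choose $\Sigma$ as in
Section~\ref{sec:gauge}, containing these poles. Then $g\in\Lambda$, and by
Theorem~\ref{connected} there is an elementary path $(g_s)$ in $\Lambda$ from
$1$ to $g$. Apply Proposition~\ref{open} to the paths $g_sg_{s_0}^{-1}$. It
shows that the coset $Ng_s$ is locally constant in $s$. Hence $g\in N$.

Let $V$ be the set of places below $F$, and $G_V=\prod_{v\in V}G(K_v)$. We have
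shown that $N$ contains the inverse image of an open subgroup of $G_V$. So $N$
is the inverse image of its closure $\overline N$ in $G_V$, and $\overline N$
is open by weak approximation. Let $v\in V\setminus T$. Again by weak
approximation, the closure of $U$ in $G_V$ contains the factor $G(K_v)$. So
$\overline N\cap G(K_v)$ is an open normal subgroup of $G(K_v)$, and by
Lemma~\ref{KT} it is the whole group. Thus $N$ is the inverse image of an open
subgroup of $\prod_{v\in V\cap T}G(K_v)$. The assertion on subnormal subgroups
follows by induction along a subnormal series. \qed

\section{Consequences and examples}\label{sec:ex}

\begin{corollary}\label{simple}
Every proper normal subgroup of $G(K)$ is central if and only if $G$ is
isotropic over all the completions $K_v$.
\end{corollary}

\begin{proof}
If $T$ is empty, the only $T$-open subgroup is $G(K)$. If $v\in T$, then
$G(K_v)$ is bounded, by the theorem of Bruhat, Tits and Rousseau \cite{Pr}. So
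it preserves a lattice in a faithful representation, and has open normal
subgroups with trivial intersection. By weak approximation, a small one meets
$G(K)$ in a proper noncentral normal subgroup.
\end{proof}

Now let $X$ be a smooth projective geometrically connected real curve, and
suppose that $G$ is defined over $\R$, with $G(\R)$ compact. Let $Z$ be the
center of $G(\R)$. For $X=\mathbb P^1$, the group $G(\R(X))$ is the rational
loop group of $G(\R)$.

\begin{corollary}
The noncentral normal subgroups of $G(\R(X))$ are exactly the groups
$$
\{g\mid (g \bmod t_1^{n_1},\dots,g \bmod t_r^{n_r})\in C\},
$$
where $t_1,\dots,t_r$ are local parameters at $r\geq0$ distinct points of
$X(\R)$, the $n_i$ are positive integers, and $C$ is a subgroup of $Z^r$.
\end{corollary}

\begin{proof}
Here $T=X(\R)$, and $G(\R(\!(t)\!))=G(\R[[t]])$. The groups listed are normal,
and they are noncentral by weak approximation. Conversely, by
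Theorem~\ref{main} and weak approximation, a noncentral normal subgroup is the
inverse image of a normal subgroup $N'$ of a connected Lie group
$P=\prod_iG(\R[t_i]/t_i^M)$. The group $[N',P]$ is normal and path connected,
so it is a connected Lie subgroup whose Lie algebra is an ideal. Since
$\operatorname{Lie}G(\R)$ is absolutely simple, this ideal is a sum of terms
$\operatorname{Lie}G(\R)\otimes(t_i^{n_i})$ with $0\leq n_i\leq M$. Discard the
indices with $n_i=0$. Then $[N',P]$ is the kernel of the reduction map from $P$
to $\prod_iG(\R[t_i]/t_i^{n_i})$. The group $N'$ contains this kernel, and its
image lies in the center, which is $Z^r$.
\end{proof}

{\it Example: an anisotropic group with $T$ empty.} The simplicity in
Corollary~\ref{simple} is not confined to isotropic groups. Let $K=\R(t)$ and
$f=t^2-2$. Let $\mathbb H$ be the real quaternions, and equip
$\mathbb H\otimes_\R K(\sqrt f)$ with the product of quaternionic conjugation
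and the nontrivial $K$-automorphism of $K(\sqrt f)$. Let $G$ be the special
unitary group of the hermitian form $\langle1,\,-1+\mathbf i\sqrt f\rangle$,
where $\mathbf i\in\mathbb H$ has square $-1$. It has type $A_3$, and it is
isotropic at every place:
\begin{itemize}
\item where $f$ is a square in $K_v$, it is $\SL_2(\mathbb H\otimes_\R K_v)$;
\item at $t=\pm\sqrt2$, the binomial series shows that $1-\mathbf i\sqrt f$ is
the square of a hermitian element, so the form is hyperbolic;
\item at a real point with $t^2<2$, it is the special unitary group of the
isotropic form $\langle1,\,1,\,-1+\sqrt{-f},\,-1-\sqrt{-f}\rangle$ over
$K_v(\sqrt{-1})$.
\end{itemize}
Over the real closures of $K$ at $t=0$ and $t=2$, the group becomes $\SU(3,1)$
and $\SL_2(\mathbb H)$ respectively. The Levi factors of their proper parabolic
subgroups have semisimple types $A_1$ and $A_1\times A_1$ respectively. So $G$
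has no proper parabolic subgroup over $K$. Thus $G$ is anisotropic, and $G(K)$
is simple modulo its center.

{\it Example: other real closed fields.} Let $R$ be a non-archimedean real
closed field, and take $G=\SU(2)$ over $R(t)$. The anisotropic places are the
points of $\mathbb P^1(R)$. Let $N$ consist of those $g$ for which $g(x)-1$ is
infinitesimal at every $x\in\mathbb P^1(R)$. It is a normal subgroup, since the
entries of unitary matrices are bounded by $1$, and it contains noncentral
constants. The variety $G$ is rational, so there are elements arbitrarily close
to $1$ at finitely many given places and equal to $-1$ at another one. Hence
$N$ is not $T$-open, and Theorem~\ref{main} fails over $R(t)$.

\end{document}
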